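\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\GL}{{\rm GL}}
\newcommand{\End}{{\rm End}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fo}{\mathfrak o}
\newcommand{\C}{\mathbb C}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}

\begin{document}

\title{Test vectors for Galois periods in families and base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields and let $\ell\neq p$ be any prime. We prove a local Langlands correspondence in families for the symmetric space $\GL_n(F)\backslash\GL_n(E)$: the endomorphism ring of its Schwartz space, with $\ell$-adic integral coefficients, is the ring $R$ of invariant functions on the moduli space of Langlands parameters of ${\rm U}(n,E/F)$. The $\GL_n(F)$-coinvariants of each block of the universal Whittaker module of $\GL_n(E)$ are free of rank one over the corresponding factor of $R$, and an explicit vector generates them. This gives the Flicker--Rallis criterion, multiplicity one and a test vector for the universal family over any coefficient ring, including rings of characteristic $\ell$. For odd $p$ we compute the periods of Bessel functions in terms of the Plancherel measure of the unitary group, and show that they define a perfect pairing on $R$. As an application, formal degrees on the unitary group measure congruences between distinguished representations.
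\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $E/F$ be a quadratic extension of $p$-adic fields, with Galois involution $\sigma$. Put $G=\GL_n(E)$ and $H=\GL_n(F)$, and let $G'={\rm U}(n,E/F)$ be the quasi-split unitary group. A representation of $G$ is called distinguished when it carries a non-zero $H$-invariant linear form. Over $\C$, the conjecture of Flicker and Rallis \cite{fli91} is a theorem: an irreducible generic representation is distinguished exactly when its parameter is conjugate-orthogonal \cite{kab04,mat11}. This means that the parameter is a base change from $G'$, stable for odd $n$ and unstable for even $n$. Beuzart-Plessis has refined this to a Plancherel formula for $H\backslash G$ \cite{bp21}.

This paper treats the same question with integral coefficients. Fix a prime $\ell\neq p$, and let $\cO$ be the ring of integers of a sufficiently large finite extension of $W(\Fl)[1/\ell]$. The centre of the category of smooth $\cO[G]$-modules is a product $\fz=\prod_b\fz_b$ over the blocks $b$. Let $N$ be the group of upper unitriangular matrices and $\psi$ a non-degenerate character of $N$ trivial on $N\cap H$. Put
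\[\cW={\rm ind}_N^G\psi=\bigoplus_b\cW_b .\]
Helm showed that $\cW_b$ is the universal family of generic representations in the block $b$ \cite{hel16b}. Helm and Moss identified $\fz$ with the ring of invariant functions on the moduli space of $n$-dimensional representations of the Weil group $W_E$ \cite{hm18}. Together these results give the local Langlands correspondence in families of Emerton and Helm \cite{eh14}.

The ring $\fz$ is also the ring of $G\times G$-endomorphisms of $C_c^\infty(G,\cO)$. So the theorem of Helm and Moss is the group case of a question that can be asked for any symmetric space. For $H\backslash G$, the conjectures of Sakellaridis and Venkatesh \cite{sv17} suggest the answer. Let $\cL$ be the moduli space of Langlands parameters of $G'$ over $\cO$ \cite{dhkm25,fs26}, and let $R$ be its ring of $\GL_n$-invariant functions. Base change gives a homomorphism $\fz\to R$, and we write $R=\prod_bR_b$ accordingly. One expects that $R$ is the endomorphism ring of
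\[\cS=C_c^\infty(H\backslash G,\cO),\]
and that a family is distinguished when it lies over ${\rm Spec}\,R$.

With complex coefficients, Delorme, Harinck and Sakellaridis have studied such relative Bernstein centres \cite{dhs21}, and Coutens has recently proved a trace Paley--Wiener theorem for $H\backslash G$ \cite{cou26}. In characteristic $\ell$, distinction has been studied for supercuspidal representations \cite{sec19}, for cuspidal representations \cite{km20,kms25}, and for $n=2$ \cite{cll24}; see also \cite{cm26} for an algebraic theory of intertwining periods. These works show that the complex results on irreducible representations can fail when $\ell$ is not banal. We know of no earlier result for the universal family at such primes.

Our main theorem settles the question for all $n$, $p$ and $\ell\neq p$. It involves the Howe vectors $v_m\in\cW$, which are explicit functions supported on $NJ_m$ for certain compact open subgroups $J_m$ (see \S\ref{prelim}). We write $V_H$ for the $H$-coinvariants of a module $V$.

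\begin{theorem}\label{thm-main}
The homomorphism $\fz\to R$ is surjective, and the following hold.
\begin{enumerate}
\item For each block $b$, the action of $\fz_b$ on $(\cW_b)_H$ factors through $R_b$, and $(\cW_b)_H$ is a free $R_b$-module of rank one. For every large $m$ the image of $v_m$ is a basis.
\item The action of $\fz$ on $\cS$ factors through $R$ and induces an isomorphism
\[R\cong\End_{\cO[G]}\big(C_c^\infty(H\backslash G,\cO)\big).\]
\end{enumerate}
\end{theorem}

Every co-Whittaker module in the block $b$, over a Noetherian $\cO$-algebra $B$, is a quotient of $\cW_b\otimes_{\fz_b}B$ for some homomorphism $\fz_b\to B$ \cite[\S 6]{hel16b}. The first corollary therefore applies to all of them.

\begin{corollary}\label{cor-families}
Let $B$ be a $\fz_b$-algebra and let $V$ be a quotient of the $B[G]$-module $\cW_b\otimes_{\fz_b}B$.
\begin{enumerate}
\item For large $m$, the image of $v_m$ generates the $B$-module $V_H$. Thus $v_m$ is a test vector for every non-zero $H$-invariant $B$-linear form on $V$.
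\item If $V=\cW_b\otimes_{\fz_b}B$, then $V_H\cong R_b\otimes_{\fz_b}B$.
\item If $B$ is reduced and the fibre of $V$ at each minimal prime is distinguished, then $V_H$ is free of rank one. In particular every fibre of $V$ is distinguished.
\end{enumerate}
\end{corollary}

The second corollary is the Flicker--Rallis criterion modulo $\ell$. Homomorphisms $x:\fz\to\Fl$ that factor through a block correspond to semisimple $\Fl$-representations of $W_E$ of dimension $n$. We put $V_x=\cW\otimes_{\fz,x}\Fl$.

\begin{corollary}\label{cor-mod}
The space of $H$-invariant linear forms on $V_x$ has dimension at most one, and the following are equivalent.
\begin{enumerate}
\item $V_x$ is distinguished.
\item Some irreducible $\Fl$-representation on which $\fz$ acts by $x$ is distinguished.
\item $x$ is the semisimplified base change of an $\Fl$-valued parameter of $G'$.
\end{enumerate}
\end{corollary}

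\begin{remark}
We do not classify the irreducible distinguished $\Fl$-representations. The invariant form on $V_x$ need not factor through the irreducible generic quotient of $V_x$. This already happens over $\C$, for the Steinberg representation of $\GL_2(E)$.
\end{remark}

The next theorem evaluates the period. Let $e_m$ be the idempotent attached to $J_m$ and its Whittaker character. We call a function $f\in e_m*C_c^\infty(G)*e_m$ a Bessel function of level $m$. For $z\in\fz$ put
\[t(z)=\int_H(z*e_m)(h)\,dh\Big/\int_He_m(h)\,dh .\]
For a tempered parameter $\phi$ of $G'$, let $\pi_\phi$ be its base change to $G$. Let $\mu$ be the Plancherel measure of $G'$, viewed as a measure on tempered parameters, for the Haar measure that gives $J_m\cap G'$ volume one.

\begin{theorem}\label{thm-period}
Suppose $p$ is odd. Let $b$ be a block and let $m$ be large.
\begin{enumerate}
\item For $z\in\fz_b$ we have $t(z)=\int z(\pi_\phi)\,d\mu(\phi)$.
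\item The form $t$ descends to $R_b$, and $R_b=\{y\in R_b[1/\ell]\mid t(yR_b)\subset\cO\}$.
\end{enumerate}
\end{theorem}

Part (1) is a statement over $\C$, and is in the spirit of the Plancherel formula of \cite{bp21}. We prove it directly, with the exact constant that is needed for the following application.

\begin{corollary}\label{cor-cong}
Suppose $p$ is odd. Let $\phi$ be a parameter of $G'$ whose base change is a sum of distinct irreducible conjugate-orthogonal representations of $W_E$. Let $x:R_b\to\cO$ be the corresponding point, and let $\rho$ be a member of the $L$-packet of $\phi$. Then the congruence ideal of $x$ is
\[x\big({\rm Ann}_{R_b}(\ker x)\big)=d(\rho)^{-1}\cO .\]
Here the formal degree $d(\rho)$ is taken for a Haar measure under which open pro-$p$ subgroups have volume a power of $p$.
\end{corollary}

Our starting point is the work of Anandavardhanan and Matringe over finite fields \cite{am20}, extended to other groups by Yang \cite{yan19}. They show that the Bessel function is a test vector for the Galois period. To do so, they use Gelfand's description of its support to replace the sum over $H$ by a sum over a twisted conjugacy class, which the base change character identity then evaluates. In \S\ref{period} we carry this argument over to $p$-adic fields, with the compact group $J_m$ in place of $N$. For odd $p$ this shows that the test vector generates a copy of $R_b$.

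It then remains to show that the test vector generates everything. As in \cite[\S 4]{am20}, the obstacle is that higher Bernstein--Zelevinsky derivatives can support forms invariant under the mirabolic subgroup of $H$, and in characteristic $\ell$ no absolute value is available to exclude them. In \S\ref{mirabolic} we remove this obstacle by using a second mirabolic subgroup, whose generic part maps onto the derivative in question. The results stated above are deduced in \S\ref{proof} and \S\ref{cong}.

\section{Preliminaries}\label{prelim}

We fix an isomorphism between $\C$ and an algebraic closure of the fraction field of $\cO$. The ring $\cO$ contains the $p$-power roots of unity, and we assume that it contains $\sqrt p$. Let $\eta$ be the quadratic character of $F^\times$ attached to $E$. Choose a character $\nu:E^\times\to\cO^\times$ of finite order that extends $\eta$, and take it tame if $p$ is odd. By base change we mean stable base change twisted by $\nu^{n-1}$. As usual, Weil groups are replaced by dense discrete subgroups in the definition of moduli spaces of parameters.

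We use the following facts about the centre.
\begin{itemize}
\item[(Z1)] Each $\fz_b$ is a reduced, flat, finitely generated $\cO$-algebra, and $\fz_b\otimes\C$ is the centre of a finite product of complex Bernstein components \cite{hel16a}.
\item[(Z2)] The module $\cW_b$ is finitely generated over $\cO[G]$ and admissible over $\fz_b$. Its $(N,\psi)$-coinvariants are free of rank one over $\fz_b$ \cite[\S\S 5--6]{hel16b}.
\item[(Z3)] For $\gamma\in W_E$ there is a monic polynomial $c_\gamma\in\fz[T]$ whose value at an irreducible complex representation is the characteristic polynomial of $\gamma$ on its semisimple parameter. The coefficients of the $c_\gamma$ generate any finite product of the $\fz_b$ as an $\cO$-algebra.
\end{itemize}
Fact (Z3) combines three results. First, $\fz$ is the ring of invariant functions on the moduli space \cite{hm18}. Second, for a dual group with torsion-free fundamental group, this ring is generated by pull-backs of invariant functions on spaces of cocycles of free groups \cite[Theorem VIII.3.6]{fs26}. Third, the invariants of several matrices are generated by coefficients of characteristic polynomials of words \cite{don92}.

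We write $z\mapsto z^\vee$ for the involution of $\fz$ with $z^\vee(\pi)=z(\pi^\vee)$. It permutes the blocks, by $b\mapsto b^\vee$.

\begin{lemma}\label{lem-param}
The map $\fz_b\to R_b$ is surjective. Its kernel $I_b$ consists of the $z$ with $z(\pi_\phi)=0$ for all tempered $\phi$. In particular $I_b^\vee=I_{b^\vee}$.
\end{lemma}

\begin{proof}
Fix $c\in W_F\smallsetminus W_E$. As in \cite[\S 8]{ggp12}, base change identifies $\cL$ with the space of pairs $(\varphi,\beta)$, where $\varphi$ is a representation of $W_E$ and $\beta$ is an invertible matrix with
\begin{equation}\label{eq-co}
\beta^{-1}\,{}^t\varphi(\gamma)\,\beta=\varphi(c\gamma^{-1}c^{-1}),\qquad \beta^{-1}\,{}^t\beta=\varphi(c^2).
\end{equation}
By \cite[Theorem VIII.3.6]{fs26}, the ring $R_b$ is generated by the invariants of tuples $(A_1,\dots,A_s,\beta)$, where $A_i=\varphi(\gamma_i)$ is an invertible endomorphism and $\beta$ is a non-degenerate bilinear form. Let $\beta'$ be an independent bilinear form on the dual space. Replacing $\det\beta^{-1}$ by $\det\beta'$, we see that each such invariant is, up to powers of the $\det A_i$, the value at $\beta'=\beta^{-1}$ of a polynomial invariant of $(A_1,\dots,A_s,\beta,\beta')$.

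By Zubkov's theorem \cite{zub05}, these polynomial invariants are generated over any infinite field by the coefficients of the characteristic polynomials of the composable words in $A_i,\beta,\beta'$ and their transposes. The same holds over $\cO$, by Nakayama's lemma in each degree. By \eqref{eq-co}, every such word specializes to some $\varphi(\gamma)$ or to its transpose. This proves surjectivity.

The scheme $\cL$ is flat and reduced \cite{dhkm25}. So $z\in I_b$ if and only if $z$ vanishes at every semisimple conjugate-orthogonal complex representation. Such a representation has the form
\begin{equation}\label{eq-shape}
\varphi_1\oplus(\varphi_1^\sigma)^\vee\oplus\varphi_0,
\end{equation}
where $\varphi_0$ is a sum of distinct irreducible conjugate-orthogonal representations. Twisting the irreducible summands of $\varphi_1$ by unramified characters gives a family in which the bounded parameters are Zariski dense. Conversely, the semisimple parameter of each $\pi_\phi$ is conjugate-orthogonal. The description of $I_b$ follows.
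\end{proof}

Let $\varpi$ be a uniformizer of $F$. Fix a character $\psi$ of $E$ that is trivial on $F$ and has conductor $\fo_E$, and put $\psi(u)=\psi(\sum u_{i,i+1})$ for $u\in N$. For $m\geq1$ let
\[J_m=\{g\in G\mid g_{ik}-\delta_{ik}\in\varpi^{m+2m(i-k)}\fo_E\},\qquad\psi_m(g)=\psi\Big(\sum_i g_{i,i+1}\Big).\]
Then $J_m$ is a pro-$p$ group, and $\psi_m$ is a character of $J_m$ that is trivial on $J_m\cap H$. These groups go back to Howe; see \cite{rod75,bar95}. We have $J_m=(J_m\cap N)B_m$, where the groups $B_m$ of lower triangular matrices in $J_m$ decrease to $\{1\}$.

Let $e_m$ be the idempotent projecting onto the $\psi_m$-equivariant vectors. The Howe vector $v_m\in e_m\cW$ is the function supported on $NJ_m=NB_m$ with $v_m(ub)=\psi(u)$ for $u\in N$ and $b\in B_m$.

We recall the functors of \cite{bz77}, without normalization; they are available over $\cO$ \cite[\S 3.1]{eh14}. Let $G_k=\GL_k(E)$, placed in the upper left corner of $G$. Let $P_k=G_{k-1}U_k$ be its mirabolic subgroup, and let $\theta_k(u)=\psi(u_{k-1,k})$ on $U_k$. For a smooth $P_k$-module $V$, let $\Psi^-V$ and $\Phi^-V$ be its coinvariants under $U_k$ and $(U_k,\theta_k)$. Let $V(U_k)$ be the kernel of $V\to\Psi^-V$. Write $[v]$ for the class of $v$ in $\Phi^-V$, and put $F_v(g)=[gv]$. The map $v\mapsto F_v$ is an isomorphism
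\[V(U_k)\cong{\rm ind}_{P_{k-1}U_k}^{P_k}(\Phi^-V\otimes\theta_k).\]
We identify $P_{k-1}\backslash G_{k-1}$ with $E^{k-1}\smallsetminus\{0\}$ by taking the last row. The derivatives of a $G$-module are $V^{(j)}=\Psi^-(\Phi^-)^{j-1}V$, and $V^{(n)}=V_{N,\psi}$.

\begin{lemma}\label{lem-howe}
Let $k\geq2$, and let $v$ be a vector in a smooth $P_k$-module that is $\psi_m$-equivariant under $J_m\cap P_k$. Then $v\in V(U_k)$, the restriction of $F_v$ to $G_{k-1}$ is supported on $P_{k-1}(J_m\cap G_{k-1})$, and $[v]$ is $\psi_m$-equivariant under $J_m\cap P_{k-1}$. Consequently, for every smooth $G$-module $V$, the map $e_mV\to V^{(n)}$ is injective.
\end{lemma}

\begin{proof}
As $\theta_k$ is non-trivial on $J_m\cap U_k$, we have $v\in V(U_k)$. Suppose $F_v(g)\neq0$, and let $x$ be the last row of $g\in G_{k-1}$. Then $\psi(xu)=\theta_k(u)$ for all $u\in J_m\cap U_k$. This means that $x_i-\delta_{k-1,i}\in\varpi^{m+2m(k-1-i)}\fo_E$ for all $i$, so $x$ is the last row of an element of $J_m\cap G_{k-1}$. The equivariance of $[v]$ is clear. It follows that $F_v(1)=[v]$ determines $v$, and iteration gives the last assertion.
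\end{proof}

\begin{lemma}\label{lem-gen}
Let $b$ be a block. For large $m$, the $b$-component of $v_m$ generates $\cW_b$ over $\cO[G]$, and its class generates $\cW_b^{(n)}$ over $\fz_b$.
\end{lemma}

\begin{proof}
A function in $\cW$ is a finite sum of functions supported on sets $NB_1g$. Each of these is a linear combination of translates of $v_m$, for all large $m$. So the submodules generated by the $v_m$ increase and exhaust $\cW$, and the first assertion follows from (Z2).

Let $\mathfrak m$ be a maximal ideal of $\fz_b$. The module $V=\cW_b/\mathfrak m\cW_b$ is non-zero by (Z2), so the image of $v_m$ in $V$ is non-zero. By Lemma \ref{lem-howe}, its class in $V^{(n)}=\cW_b^{(n)}/\mathfrak m\cW_b^{(n)}$ is non-zero. Since $\cW_b^{(n)}$ is free of rank one, the second assertion follows.
\end{proof}

\section{The period of a Bessel function}\label{period}

In this section $p$ is odd and the coefficients are complex. Let $w_0$ be the antidiagonal permutation matrix, and put
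\[\tau(g)=w_0\,{}^tg\,w_0,\qquad\kappa(g)=\sigma\tau(g)^{-1}.\]
We take $G'$ to be the group of fixed points of $\kappa$. Let $\mathfrak X$ be the $F$-vector space of matrices fixed by $\sigma\tau$, and let
\[X=\mathfrak X\cap G=\{x\in G\mid x\kappa(x)=1\}.\]
The group $G$ acts on $X$ by $y\cdot x=yx\kappa(y)^{-1}$, and preserves the measure $|\det x|_F^{-n}dx$. The following is the $p$-adic counterpart of \cite[Lemma 3.3]{am20}.

\begin{proposition}\label{prop-match}
For every Bessel function $f$ of level $m$,
\[\int_Hf\Big/\int_He_m=\int_Xf\Big/\int_Xe_m .\]
\end{proposition}

Conjugation by ${\rm diag}(\varpi^{2m},\varpi^{4m},\dots,\varpi^{2nm})$ commutes with $\sigma$ and $\tau$, and preserves the two measures. We may therefore replace $(J_m,\psi_m)$ by
\[K=1+\varpi^mM,\qquad\chi(1+y)=\psi\big(\varpi^{-2m}\tr(Y_0y)\big).\]
Here $M={\rm Mat}_n(\fo_E)$, and $Y_0$ has ones just below the diagonal and zeros elsewhere. Note that $\chi\circ\tau=\chi$, $\chi\circ\sigma=\chi^{-1}$ and $\chi\circ\kappa=\chi$. The first lemma replaces Gelfand's description of the support of the Bessel function.

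\begin{lemma}\label{lem-support}
If a Bessel function is non-zero on the double coset $D=KgK$, then $\tau(D)=D$.
\end{lemma}

\begin{proof}
We have $\chi(k)=\chi(g^{-1}kg)$ on $K\cap gKg^{-1}=1+\varpi^m(M\cap gMg^{-1})$. Passing to dual lattices gives $Y_0-gY_0g^{-1}\in\varpi^m(M+gMg^{-1})$. Hence $gYg^{-1}=Y'$ for some $Y,Y'\in Y_0+\varpi^mM$.

Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis. For $Y\in Y_0+\varpi^mM$, the matrix with columns $\epsilon_1,Y\epsilon_1,\dots,Y^{n-1}\epsilon_1$ lies in $K$, and it conjugates $Y$ to a companion matrix. So two elements of $Y_0+\varpi^mM$ with the same characteristic polynomial are $K$-conjugate. Changing $g$ within $D$, we may thus assume that $g$ commutes with $Y$. Then $g$ is a polynomial in $Y$. For the same reason $\tau(Y)=kYk^{-1}$ with $k\in K$, and so $\tau(g)=kgk^{-1}$.
\end{proof}

\begin{lemma}\label{lem-volume}
If $g\in G$ is fixed by $\sigma$ and by $\tau$, then
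\[\frac{\vol_H(K^\sigma gK^\sigma)}{\vol_H(K^\sigma)}=\frac{\vol_X(K\cdot g)}{\vol_X(K\cdot1)}.\]
\end{lemma}

\begin{proof}
Let $M_F={\rm Mat}_n(\fo_F)$. The left side is the index $[M_F:M_F\cap gM_Fg^{-1}]$.

The orbit map $y\mapsto y\cdot g$ has differential $\alpha(y)=yg+g\,\sigma\tau(y)$ at the identity, and $\alpha$ maps onto $\mathfrak X$. The Cayley transform is a measure-preserving bijection from $\varpi^mM\cap\ker\alpha$ to the stabilizer of $g$ in $K$. Hence
\[\vol_X(K\cdot g)=|\det g|_F^{-n}\,\vol_{\mathfrak X}\big(\varpi^m\alpha(M)\big).\]
As $p$ is odd, $\alpha(M)=(Mg+gM)\cap\mathfrak X$.

Write $\fo_E=\fo_F\oplus\delta\fo_F$ with $\sigma(\delta)=-\delta$. The lattice $L=M_Fg+gM_F$ is $\tau$-stable, so it is the sum of its eigenlattices $L^+$ and $L^-$. Then $\alpha(M)=L^+\oplus\delta L^-$. This is the image of $L$ under the isomorphism ${\rm Mat}_n(F)\to\mathfrak X$ given by $y^++y^-\mapsto y^++\delta y^-$, which does not depend on $g$. The right side of the lemma is therefore
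\[|\det g|_F^{-n}\frac{\vol(L)}{\vol(M_F)}=[M_F+gM_Fg^{-1}:M_F].\]
The two indices agree, because $M_F$ and $gM_Fg^{-1}$ have the same volume.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-match}]
We use Glauberman's lemma \cite{gla64}, which passes to profinite limits. Suppose a finite $2$-group acts compatibly on a pro-$p$ group and on a homogeneous space for that group. Then the space has fixed points, and the fixed subgroup permutes them transitively. We apply this to $K\times K$ acting on a double coset $D$ in the support of $f$.

By Lemma \ref{lem-support}, $D$ is $\sigma$-stable if and only if it is $\sigma\tau$-stable. If it is neither, it meets neither $H$ nor $X$. Otherwise $D$ contains an element $g$ fixed by both $\sigma$ and $\tau$, and
\[D\cap H=K^\sigma gK^\sigma,\qquad D\cap X=K\cdot g.\]
The function $f$ takes the constant value $f(g)$ on both sets, since $\chi$ is trivial on $K^\sigma$ and $\chi\circ\kappa=\chi$. By Lemma \ref{lem-volume}, $D$ contributes equally to the two sides.
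\end{proof}

To evaluate the integral over $X$ we need three known results. Normalize the measure on $X$ so that on the orbit of $1$ it is the quotient of the Haar measures of $G$ and $G'$.
\begin{itemize}
\item[(B1)] Every $f\in C_c^\infty(G)$ has a stable base change transfer $f'\in C_c^\infty(G')$. The matching of orbital integrals extends to singular semisimple elements, with Kottwitz signs \cite{kot88,lab99}. At the identity it reads
\[f'(1)=\int_Xf(x)\,\eta(\det x)^{n-1}dx.\]
\item[(B2)] Let $\phi$ be tempered, with stable character $S\Theta_\phi$ and stable base change $\Pi_\phi$. Then $S\Theta_\phi(f')=\tr(\Pi_\phi(f)T)$, where $T$ is the $\kappa$-intertwining operator that fixes the $\psi$-Whittaker functional \cite[Theorem 3.2.1]{mok15}.
\item[(B3)] The Plancherel density of $G'$ is constant on tempered $L$-packets \cite{sha90,bp21}. Thus $f'(1)=\int S\Theta_\phi(f')\,d\mu(\phi)$, where $\mu$ has full support and the mass of a discrete $\phi$ is the formal degree of any member of its packet.
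\end{itemize}
For (B2), note that a diagonal matrix conjugates the pair $(\kappa,\psi)$ to the pinned automorphism and Whittaker datum used in \cite{mok15}.

\begin{proof}[Proof of Theorem \ref{thm-period}(1)]
We prove the formula for all $z\in\fz_b\otimes\C$. Let $f=z*e_m$. Since $J_m\cap X=J_m\cdot1$ and $J_m\cap G'$ has volume one, we have $\int_Xe_m=1$. So Proposition \ref{prop-match} gives $t(z)=\int_Xf$.

Apply (B1)--(B3) to the function $f\cdot(\nu\circ\det)^{n-1}$. As $\det x\in F^\times$ for $x\in X$, and $\pi_\phi=\Pi_\phi\otimes\nu^{n-1}$, we obtain
\[t(z)=\int\tr\big(\pi_\phi(f)T\big)\,d\mu(\phi)=\int z(\pi_\phi)\,\tr(T\mid e_m\pi_\phi)\,d\mu(\phi).\]
Only the $\pi_\phi$ in the block $b$ contribute. Such a representation is generic, so it is a quotient of $\cW_b\otimes\C$, and $e_m\pi_\phi\neq0$ by Lemma \ref{lem-gen}. By Lemma \ref{lem-howe}, the Whittaker functional is injective on $e_m\pi_\phi$. Hence this space is a line, on which $T$ acts trivially.
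\end{proof}

\section{Restriction to mirabolic subgroups}\label{mirabolic}

We return to coefficients in $\cO$ and to arbitrary $p$. The first lemma is an integral form of a lemma of Kable \cite[Proposition 1]{kab04}; for finite fields see \cite[\S 4]{am20}. By a unit we mean here a power of $p$.

\begin{lemma}\label{lem-kable}
Let $k\geq2$, let $V$ be a smooth $\cO[P_k]$-module, and let $Q$ be an $\cO$-module. Let $\lambda:V\to Q$ be a linear map that transforms under $P_k(F)$ by $|\det|_F^a$, with $a\in\mathbb Z$. There is a unique $\lambda^-:\Phi^-V\to Q$, transforming under $P_{k-1}(F)$ by $|\det|_F^{a+1}$, such that
\begin{equation}\label{eq-kable}
\lambda(v)=\int_{F^{k-1}\smallsetminus\{0\}}|\det g_x|_F^{-a-1}\,\lambda^-\big(F_v(g_x)\big)\,dx\qquad(v\in V(U_k)).
\end{equation}
Here $g_x\in\GL_{k-1}(F)$ is any matrix with last row $x$. Moreover:
\begin{enumerate}
\item[(a)] If $\lambda^-=0$, then $\lambda$ factors through $\Psi^-V$.
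\item[(b)] If $\lambda$ kills a $U_k$-stable submodule $S\subset V$, then $\lambda^-$ kills the image of $S$.
\item[(c)] If $v$ is $\psi_m$-equivariant under $J_m\cap P_k$, then $\lambda(v)$ is a unit times $\lambda^-([v])$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $V(U_k)$ as a space of compactly supported sections over $E^{k-1}\smallsetminus\{0\}$. An element $u\in U_k$ acts at the point $x$ by $\psi(xu)$. This character is trivial on $U_k(F)$ exactly when $x\in F^{k-1}$. So the $U_k(F)$-coinvariants of $V(U_k)$ are the sections over $F^{k-1}\smallsetminus\{0\}$. This set is a single orbit of $\GL_{k-1}(F)$, with stabilizer $P_{k-1}(F)$, and Frobenius reciprocity gives \eqref{eq-kable}. All the volumes involved lie in $\mathbb Z[1/p]$.

Part (a) is immediate, and (c) follows from Lemma \ref{lem-howe}. For (b), take $v\in S$, and let $v'\in S$ be its average against $\theta_k^{-1}$ over a large lattice in $U_k$. Then $v'\in V(U_k)$, and $F_{v'}$ is $F_v$ cut off to a small ball around $x=(0,\dots,0,1)$. On this ball we may choose $g_x$ so close to $1$ that it fixes $v$. So $\lambda(v')$ is a unit times $\lambda^-([v])$.
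\end{proof}

Let $V$ be a smooth $G$-module and let $\lambda:V\to Q$ be $H$-invariant. Put $\lambda_1=\lambda$ and $\lambda_{j+1}=\lambda_j^-$. Thus $\lambda_j$ is defined on $(\Phi^-)^{j-1}V$, and $\lambda_n$ on $V^{(n)}$.

The next lemma is where the theorem of Helm and Moss enters. A superscript $[r]$ will denote an object attached to $\GL_r(E)$.

\begin{lemma}\label{lem-onto}
Let $1\leq j<n$ and $r=n-j$. Let $s$ be the permutation matrix with $s\epsilon_i=\epsilon_{i+r}$, indices being read modulo $n$. Let $S\subset\cW$ be a submodule that is stable under $\fz$ and $G_r$, and contains $sv_m$ for all $m$. Then $S\to\cW^{(j)}$ is surjective.
\end{lemma}

\begin{proof}
Let $LU$ be the standard parabolic subgroup of type $(r,j)$. The double coset $Ns^{-1}LU$ is open. For $g$ in any other double coset, $\psi$ is non-trivial on $N\cap gUg^{-1}$, so the other double cosets contribute nothing to $\cW_U$. Integration over $U$ on the open one identifies the normalized Jacquet module of $\cW$ with $\cW^{[r]}\otimes\cW^{[j]}$. This is the argument of \cite[\S 2]{bh03}, and it is valid over $\cO$.

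The function $sv_m$ is supported on the open double coset. Its image is, up to the modulus character, the function
\[l\mapsto\int_Uv_m(s^{-1}lus)\,du .\]
Since $s^{-1}Us$ is lower triangular, this is a unit times $v_m^{[r]}\otimes v_m^{[j]}$. Taking Whittaker coinvariants on the second factor gives
\[\cW^{(j)}\cong\cW^{[r]}\otimes(\cW^{[j]})^{(j)}.\]
The image $\overline S$ of $S$ contains the classes of all the $v_m^{[r]}\otimes v_m^{[j]}$.

The submodule $\overline S$ is stable under $\fz$. It is stable under $G_r$, and hence under $\fz^{[r]}$. On the normalized Jacquet module we have
\[c_\gamma=c_\gamma^{[r]}\,c_\gamma^{[j]}.\]
Indeed this holds over $\C$, and the module is torsion-free. As $c_\gamma^{[r]}$ is monic, the coefficients of $c_\gamma^{[j]}$ are polynomials in those of $c_\gamma$ and $c_\gamma^{[r]}$. So they preserve $\overline S$. Each vector involves only finitely many blocks, so (Z3) shows that $\overline S$ is stable under $\fz^{[j]}$. Lemma \ref{lem-gen}, for $\GL_r(E)$ and for $\GL_j(E)$, now gives $\overline S=\cW^{(j)}$.
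\end{proof}

\begin{proposition}\label{prop-cyclic}
For each block $b$ and each large $m$, the image of $v_m$ generates $(\cW_b)_H$ over $\fz_b$.
\end{proposition}

\begin{proof}
Let $\Lambda:\cW\to\cW_H$ be the projection. By uniqueness in Lemma \ref{lem-kable}, the map $\Lambda_n:\cW^{(n)}\to\cW_H$ is $\fz$-linear. By Lemmas \ref{lem-gen} and \ref{lem-kable}(c), it is enough to show that $\Lambda_n$ is surjective. Let $Q$ be its cokernel and let $\lambda:\cW\to Q$ be the projection. Then $\lambda$ kills $zv_m$ for all $z\in\fz$ and all $m$. We must show that $\lambda=0$.

We first claim that any $H$-invariant map $\lambda'$ on $\cW$ that kills all the $zv_m$ also kills $gzv_m$ for $g\in P_n$. By Lemmas \ref{lem-gen} and \ref{lem-kable}(c) we have $\lambda'_n=0$. By Lemma \ref{lem-howe}, the vector $v=gzv_m$ lies in $\cW(U_n)$, and the values of $F_v$ on $G_{n-1}$ are multiples of $P_{n-1}$-translates of $[zv_m]$. The vector $[zv_m]$ again satisfies the hypothesis of that lemma. Applying \eqref{eq-kable} $n-1$ times therefore expresses $\lambda'(v)$ in terms of $\lambda'_n$, and the claim follows.

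Let $\iota(g)=w\,{}^tg^{-1}w^{-1}$, where $w$ is antidiagonal with entries alternately $1$ and $-1$. This involution preserves $H$, $(N,\psi)$ and $(J_m,\psi_m)$. So it acts on $\cW$, fixes each $v_m$, and normalizes the action of $\fz$. It maps $P_n$ onto the stabilizer $P^*$ of $\epsilon_1$. The claim, applied to $\lambda\circ\iota$, shows that $\lambda$ kills $gzv_m$ for all $g\in P^*$.

We now prove that $\lambda_j=0$ by descending induction on $j$. We know this for $j=n$. Let $j<n$ and assume $\lambda_{j+1}=0$. By Lemma \ref{lem-kable}(a), $\lambda_j$ factors through $\cW^{(j)}$. Take $r$ and $s$ as in Lemma \ref{lem-onto}, and let $S$ be the span of the vectors $sgzv_m$ with $g\in P^*$, $z\in\fz$ and $m\geq1$. Since $s\in H$, the map $\lambda$ kills $S$.

The module $S$ is stable under $sP^*s^{-1}$, which is the stabilizer of $\epsilon_{r+1}$. This group contains $G_r$ and $U_{r+2},\dots,U_n$. Applying Lemma \ref{lem-kable}(b) for $k=n,\dots,r+2$, we find that $\lambda_j$ kills the image of $S$. By Lemma \ref{lem-onto}, $S$ maps onto $\cW^{(j)}$. Hence $\lambda_j=0$. For $j=1$ this says that $\lambda=0$.
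\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{proof}

The surjectivity of $\fz\to R$ is Lemma \ref{lem-param}. The group $G$ acts on $\cS$ by right translation. Let $\xi_m^\pm\in\cS$ be the function supported on $HJ_m$ with $\xi_m^\pm(hk)=\psi_m(k)^{\pm1}$, and put $\xi_m=\xi_m^+$. Let $\langle\,,\rangle$ be the invariant bilinear form on $\cS$, normalized by $\langle\xi_m,\xi_m^-\rangle=1$. Unfolding the action of $z*e_m$ on $\xi_m$ gives
\begin{equation}\label{eq-t}
\langle z\xi_m,\xi_m^-\rangle=(z\xi_m)(1)=t(z).
\end{equation}

Both $\cW_H$ and $\cS_{N,\psi^{-1}}$ are modules of two-sided coinvariants of $C_c^\infty(G,\cO)$. So $g\mapsto g^{-1}$ induces an isomorphism
\begin{equation}\label{eq-dual}
\cW_H\cong\cS_{N,\psi^{-1}} .
\end{equation}
It carries $z$ to $z^\vee$, and the class of $v_m$ to a unit times the class of $\xi_m^-$. Proposition \ref{prop-cyclic}, applied to $\psi^{-1}$, then shows that the class of $\xi_m$ generates $\cS_b^{(n)}$ for large $m$. By Lemma \ref{lem-howe} we get
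\begin{equation}\label{eq-cyc}
e_m\cS_b=\fz_b\,\xi_m\cong\cS_b^{(n)} .
\end{equation}
The same statements hold with $\psi^{-1}$ and $\xi_m^-$ in place of $\psi$ and $\xi_m$.

\begin{lemma}\label{lem-tempered}
If $\cS'$ is a non-zero submodule of $\cS$, then $\cS'^{(n)}\neq0$.
\end{lemma}

\begin{proof}
As $\cS$ is torsion-free, we may extend scalars to $\C$. The representation $L^2(H\backslash G)$ is tempered \cite{bp18,bp21}. Its Plancherel decomposition is given on $\cS\otimes\C$ by equivariant maps to irreducible tempered representations \cite{ber88}. One of these maps is non-zero on $\cS'$. Tempered representations of $G$ are generic, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem-ann}
For large $m$, the annihilator of $\xi_m$ in $\fz_b$ is $I_b$, and $I_b$ kills $\cS$.
\end{lemma}

\begin{proof}
If $z\in\fz_b$ kills $\xi_m$, then $(z\cS)^{(n)}=0$ by \eqref{eq-cyc}, and so $z\cS=0$ by Lemma \ref{lem-tempered}. Thus $\xi_m$ and $\cS$ have the same annihilator in $\fz_b$, and it can be computed over $\C$.

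Suppose $p$ is odd. Let $z^*\in\fz_b\otimes\C$ be the adjoint of $z$, so that $z^*(\pi)=\overline{z(\pi)}$ for unitary $\pi$. By \eqref{eq-t} and Theorem \ref{thm-period}(1),
\[\|z\xi_m\|^2=t(z^*z)=\int|z(\pi_\phi)|^2\,d\mu(\phi).\]
Since $\mu$ has full support, this vanishes exactly when $z\in I_b$, by Lemma \ref{lem-param}.

For $p=2$ we use instead the complex Flicker--Rallis criterion \cite{mat11}. It says that the irreducible tempered quotients of $\cS\otimes\C$ are exactly the $\pi_\phi$. If $z$ kills $\cS$, then it kills all of these, so $z\in I_b$. Conversely, an element of $I_b$ kills every representation in the Plancherel decomposition, and hence kills $\cS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By \eqref{eq-cyc} and Lemma \ref{lem-ann}, $\cS_b^{(n)}$ is free of rank one over $R_b$, with basis the class of $\xi_m$. The same holds for $\psi^{-1}$. Since $I_b^\vee=I_{b^\vee}$, part (1) follows from \eqref{eq-dual}.

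For (2), consider the maps
\[R_b\longrightarrow\End_{\cO[G]}(\cS_b)\longrightarrow\End_{\fz_b}\big(\cS_b^{(n)}\big)=R_b .\]
The first exists by Lemma \ref{lem-ann}, and the composite is the identity. The image of an endomorphism in the kernel of the second map has no Whittaker coinvariants, so it is zero by Lemma \ref{lem-tempered}. Both maps are therefore isomorphisms. Taking the product over $b$ gives (2).
\end{proof}

\begin{remark}
The argument given for $p=2$ in Lemma \ref{lem-ann} applies to every $p$. So Theorem \ref{thm-main} does not depend on the endoscopic classification \cite{mok15}. Theorem \ref{thm-period} and Corollary \ref{cor-cong} do depend on it, through (B2) and (B3).
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor-families}]
Taking coinvariants is right exact and commutes with $\otimes_{\fz_b}B$. This gives (1) and (2). By (1), $V_H\cong B/\mathfrak a$ for some ideal $\mathfrak a$. Under the hypothesis of (3), $\mathfrak a$ lies in every minimal prime of $B$, so $\mathfrak a=0$.
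\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-mod}]
Let $b$ be the block of $x$. By Corollary \ref{cor-families}, $(V_x)_H$ has dimension one if $x(I_b)=0$, and is zero otherwise. The condition $x(I_b)=0$ says that $x$ is a point of ${\rm Spec}\,R_b$. This is equivalent to (3), because the map from $\cL$ to its invariant-theoretic quotient is surjective on geometric points \cite{ses77}.

The module $V_x$ is admissible and finitely generated, so it has finite length \cite[II.5]{vig96}. Hence (1) implies (2). Finally, a distinguished irreducible representation embeds in the smooth dual of $\cS\otimes\Fl$. Since $I_{b^\vee}$ kills $\cS$, the ideal $I_b$ kills this dual. So (2) implies $x(I_b)=0$.
\end{proof}

\section{Congruences and formal degrees}\label{cong}

In this section $p$ is odd. Bonnaf\'e and Kessar \cite{bk08} and Li and Shotton \cite{ls23} have used perfect trace forms to study the endomorphism rings of finite Gelfand--Graev representations. Our use of $t$ is modelled on theirs, and on Hida's computation of congruence ideals from self-dual lattices \cite{hid81}.

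\begin{proof}[Proof of Theorem \ref{thm-period}(2)]
By \eqref{eq-t} and Lemma \ref{lem-ann}, the form $t$ is $\cO$-valued and descends to $R_b$.

Let $e_m^-$ be the idempotent attached to $\psi_m^{-1}$. The modules $e_m\cS$ and $e_m^-\cS$ have bases indexed by the same set, namely the double cosets $HgJ_m$ such that $\psi_m$ is trivial on $J_m\cap g^{-1}Hg$. In these bases the form $\langle\,,\rangle$ is diagonal, and its diagonal entries are powers of $p$. Hence an element of $e_m\cS[1/\ell]$ lies in $e_m\cS$ as soon as it pairs integrally with $e_m^-\cS$.

Now let $y\in R_b[1/\ell]$ satisfy $t(yR_b)\subset\cO$. The vector $y\xi_m$ is orthogonal to every block other than $b^\vee$. By \eqref{eq-cyc} for $\psi^{-1}$, the module $e_m^-\cS_{b^\vee}$ consists of the vectors $z^\vee\xi_m^-$ with $z\in\fz_b$. We have
\[\langle y\xi_m,z^\vee\xi_m^-\rangle=t(yz)\in\cO .\]
So $y\xi_m$ lies in $e_m\cS_b=R_b\xi_m$, and $y\in R_b$.
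\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-cong}]
The base change of $\phi$ has finite image, so $x$ takes values in $\cO$ once $\cO$ is large enough. In the decomposition \eqref{eq-shape} of this parameter we must have $\varphi_1=0$. Hence $x$ is an isolated point of the reduced scheme ${\rm Spec}\,R_b[1/\ell]$. Let $\varepsilon\in R_b[1/\ell]$ be the corresponding idempotent. As $R_b$ is flat, the congruence ideal of $x$ is $\{a\in\cO\mid a\varepsilon\in R_b\}$.

The only tempered parameter lying over $x$ is $\phi$. So Theorem \ref{thm-period}(1) and (B3) give $t(\varepsilon)=d(\rho)$, up to a power of $p$. For $z\in R_b$ we have $t(a\varepsilon z)=a\,x(z)\,t(\varepsilon)$. By Theorem \ref{thm-period}(2), $a\varepsilon$ lies in $R_b$ if and only if $a\,d(\rho)\in\cO$.
\end{proof}

\begin{remark}
Thus $\pi_\phi$ is congruent to a different point of the distinguished spectrum precisely when $d(\rho)^{-1}$ is not an $\ell$-adic unit. If the base change of $\phi$ has $s$ irreducible summands, the formal degree formula of \cite{bp21} gives $d(\rho)=2^{-s}|\gamma(0,\phi,{\rm Ad})|$, up to a power of $\sqrt p$. For $n=1$ the congruence ideal is generated by $q+1$ when $E/F$ is unramified, where $q$ is the residual cardinality of $F$, and by $2$ when $E/F$ is ramified. This agrees with a direct computation in the group algebra of $E^\times/F^\times$.
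\end{remark}

\begin{thebibliography}{DHKM25}

\bibitem[AM20]{am20} U.~K. Anandavardhanan and N. Matringe, \emph{Test vectors for finite periods and base change}, Adv. Math. \textbf{360} (2020).

\bibitem[Bar95]{bar95} E.~M. Baruch, \emph{Local factors attached to representations of $p$-adic groups and strong multiplicity one}, Ph.D. thesis, Yale University, 1995.

\bibitem[Ber88]{ber88} J. Bernstein, \emph{On the support of Plancherel measure}, J. Geom. Phys. \textbf{5} (1988).

\bibitem[BZ77]{bz77} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups. I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977).

\bibitem[BP18]{bp18} R. Beuzart-Plessis, \emph{On distinguished square-integrable representations for Galois pairs and a conjecture of Prasad}, Invent. Math. \textbf{214} (2018).

\bibitem[BP21]{bp21} R. Beuzart-Plessis, \emph{Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. \textbf{225} (2021).

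\bibitem[BK08]{bk08} C. Bonnaf\'e and R. Kessar, \emph{On the endomorphism algebras of modular Gelfand--Graev representations}, J. Algebra \textbf{320} (2008).

\bibitem[BH03]{bh03} C.~J. Bushnell and G. Henniart, \emph{Generalized Whittaker models and the Bernstein center}, Amer. J. Math. \textbf{125} (2003).

\bibitem[CM26]{cm26} F. Chen and N. Matringe, \emph{The algebraic theory of non-archimedean intertwining periods}, arXiv:2610.17783 (2026).

\bibitem[Cou26]{cou26} J. Coutens, \emph{A trace Paley--Wiener theorem for $\GL_n(F)\backslash\GL_n(E)$, with $E/F$ a quadratic extension of non-Archimedean local fields}, arXiv:2610.15432 (2026).

\bibitem[CLL24]{cll24} P. Cui, T. Lanard, and H. Lu, \emph{Modulo $\ell$ distinction problems}, Compos. Math. \textbf{160} (2024).

\bibitem[DHKM25]{dhkm25} J.-F. Dat, D. Helm, R. Kurinczuk, and G. Moss, \emph{Moduli of Langlands parameters}, J. Eur. Math. Soc. \textbf{27} (2025).

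\bibitem[DHS21]{dhs21} P. Delorme, P. Harinck, and Y. Sakellaridis, \emph{Paley--Wiener theorems for a $p$-adic spherical variety}, Mem. Amer. Math. Soc. \textbf{269} (2021).

\bibitem[Don92]{don92} S. Donkin, \emph{Invariants of several matrices}, Invent. Math. \textbf{110} (1992).

\bibitem[EH14]{eh14} M. Emerton and D. Helm, \emph{The local Langlands correspondence for $\GL_n$ in families}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[FS26]{fs26} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, Ast\'erisque \textbf{466} (2026).

\bibitem[Fli91]{fli91} Y.~Z. Flicker, \emph{On distinguished representations}, J. Reine Angew. Math. \textbf{418} (1991).

\bibitem[GGP12]{ggp12} W.~T. Gan, B.~H. Gross, and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque \textbf{346} (2012).

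\bibitem[Gla64]{gla64} G. Glauberman, \emph{Fixed points in groups with operator groups}, Math. Z. \textbf{84} (1964).

\bibitem[Hel16a]{hel16a} D. Helm, \emph{The Bernstein center of the category of smooth $W(k)[\GL_n(F)]$-modules}, Forum Math. Sigma \textbf{4} (2016).

\bibitem[Hel16b]{hel16b} D. Helm, \emph{Whittaker models and the integral Bernstein center for $\GL_n$}, Duke Math. J. \textbf{165} (2016).

\bibitem[HM18]{hm18} D. Helm and G. Moss, \emph{Converse theorems and the local Langlands correspondence in families}, Invent. Math. \textbf{214} (2018).

\bibitem[Hid81]{hid81} H. Hida, \emph{Congruences of cusp forms and special values of their zeta functions}, Invent. Math. \textbf{63} (1981).

\bibitem[Kab04]{kab04} A.~C. Kable, \emph{Asai $L$-functions and Jacquet's conjecture}, Amer. J. Math. \textbf{126} (2004).

\bibitem[Kot88]{kot88} R.~E. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. \textbf{127} (1988).

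\bibitem[KM20]{km20} R. Kurinczuk and N. Matringe, \emph{Characterisation of the poles of the $\ell$-modular Asai $L$-factor}, Bull. Soc. Math. France \textbf{148} (2020).

\bibitem[KMS25]{kms25} R. Kurinczuk, N. Matringe, and V. S\'echerre, \emph{Cuspidal $\ell$-modular representations of $\GL_n(F)$ distinguished by a Galois involution}, Forum Math. Sigma \textbf{13} (2025).

\bibitem[Lab99]{lab99} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque \textbf{257} (1999).

\bibitem[LS23]{ls23} T.-J. Li and J. Shotton, \emph{On endomorphism algebras of Gelfand--Graev representations II}, Bull. Lond. Math. Soc. \textbf{55} (2023).

\bibitem[Mat11]{mat11} N. Matringe, \emph{Distinguished generic representations of $\GL(n)$ over $p$-adic fields}, Int. Math. Res. Not. (2011).

\bibitem[Mok15]{mok15} C.~P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. \textbf{235} (2015).

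\bibitem[Rod75]{rod75} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math., vol. 466, Springer, 1975.

\bibitem[SV17]{sv17} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem[S\'ec19]{sec19} V. S\'echerre, \emph{Supercuspidal representations of $\GL_n(F)$ distinguished by a Galois involution}, Algebra Number Theory \textbf{13} (2019).

\bibitem[Ses77]{ses77} C.~S. Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. \textbf{26} (1977).

\bibitem[Sha90]{sha90} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. \textbf{132} (1990).

\bibitem[Vig96]{vig96} M.-F. Vign\'eras, \emph{Repr\'esentations $\ell$-modulaires d'un groupe r\'eductif $p$-adique avec $\ell\neq p$}, Progr. Math., vol. 137, Birkh\"auser, 1996.

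\bibitem[Yan19]{yan19} C. Yang, \emph{Distinguished representations, Shintani base change and a finite field analogue of a conjecture of Prasad}, arXiv:1905.12205 (2019).

\bibitem[Zub05]{zub05} A.~N. Zubkov, \emph{Invariants of mixed representations of quivers I}, J. Algebra Appl. \textbf{4} (2005).

\end{thebibliography}
\end{document}
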